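\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\1{\mathbf{1}}
\def\fo{f_{obj}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{A performance analysis framework for the Lov\'asz semidefinite program on random graphs of every density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1982 Juh\'asz \cite{Juh} located the Lov\'asz number $\vartheta$ of the random graph $G(n,p)$ between $\frac12$ and $2$ times $\sqrt{n(1-p)/p}$. Potechin and Xu \cite{PX} recently proved that for $p=\frac12$ the correct constant is $1$. We determine the constant for all densities. Whenever $np(1-p)\to\infty$, we show that $\vartheta=(\kappa(p)+o(1))\sqrt{n(1-p)/p}$ with high probability, for an explicit function $\kappa$ with $\kappa(0)=2$ and $\kappa(p)\kappa(1-p)=1$. Following Stojnic's analysis of noisy compressed sensing \cite{Sto}, we apply a one-sided comparison with an auxiliary Gaussian problem to both the program and its dual. Gordon's inequality is not available for constraints on random entries of a matrix, so we prove a substitute. As an application we find the sharp threshold at which the program recovers a planted clique.
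\end{abstract}

\noindent{\bf Index Terms: Lov\'asz number; random graphs; semidefinite programming; Gaussian comparison; planted clique.}

\section{Introduction}

Let $G$ be a graph on $[n]$, let $\Omega$ be its set of non-edges, and let $J$ be the all-ones matrix. The Lov\'asz number \cite{Lov} is
\begin{equation}\label{primal}
\vartheta(G)=\max\{\langle J,X\rangle:\ X\succeq0,\ \tr X=1,\ X_{ij}=0\text{ for all edges }ij\text{ of }G\}.
\end{equation}
By duality it equals
\begin{equation}\label{dual}
\fo(\Omega)=\min\{t:\ Y\succeq0,\ Y_{ii}\le t-1\text{ for all }i,\ Y_{ij}=-1\text{ for all }ij\in\Omega\}.
\end{equation}
It is the basic efficiently computable upper bound on the independence number and the Shannon capacity. We ask for its value when $G\sim G(n,p)$.

For fixed $p$, Juh\'asz \cite{Juh} showed that $\vartheta(G)/\sqrt{n(1-p)/p}$ is asymptotically between $\frac12$ and $2$. Coja-Oghlan \cite{CO} extended the order of magnitude to sparse graphs and their complements. For graphs of large bounded degree, sharp constants in the corresponding vector coloring problems were found by Banks, Kleinberg and Moore \cite{BKM} and by Banks and Trevisan \cite{BT}. For dense graphs the constant stayed unknown until Potechin and Xu \cite{PX} proved $\vartheta(G(n,\frac12))=(1+o(1))\sqrt n$, using an iterative construction and graph matrices. Random circulant graphs were then treated in \cite{Circ}. To our knowledge, the constant was not known for any fixed $p\ne\frac12$.

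The natural guess that the constant is always $1$ turns out to be false. Let $\xi$ have the semicircle density $\frac1{2\pi}\sqrt{4-y^2}$ on $[-2,2]$. For $0<p<1$ define $b\in(-2,2)$ and $\mu_\pm$ by
\begin{equation}\label{defb}
\E[\xi(\xi-b)_+]=1-p,\qquad \mu_+=\E(\xi-b)_+,\qquad \mu_-=\E(b-\xi)_+ .
\end{equation}
We will prove that for every $p=p(n)$ with $np(1-p)\to\infty$, with high probability,
\begin{equation}\label{main}
\vartheta(G)=(1+o(1))\,\vartheta_n(p),\qquad\text{where }\ \vartheta_n(p)=\sqrt{n\mu_+/\mu_-}.
\end{equation}

The plan comes from Stojnic \cite{Sto}. There, Gordon's inequality \cite{Gor} replaces a Gaussian matrix by Gaussian vectors. The inequality is one-sided, but it is applied both to a convex program and to its Lagrange dual, and the two bounds meet. For the minimum of a convex function $\Phi$ over the kernel of a Gaussian $m\times N$ matrix, this leads to the auxiliary problem
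\begin{equation}\label{aux}
\min\{\Phi(z):\ \langle h,z\rangle\ge\sqrt m\,|z|\},\qquad h\sim N(0,I_N).
\end{equation}
The constraints in \eqref{dual} are far from Gaussian, since they fix randomly chosen entries. Our main step shows that \eqref{aux} still gives an upper bound for such constraints when $\Phi$ depends on the spectrum of a matrix.

Several other ideas are borrowed. We use an adaptive interpolation in the sense of Barbier and Macris \cite{BM}, a leave-one-out expansion as in El Karoui \cite{EK}, and the entropy argument of Falik and Samorodnitsky \cite{FS}. Approximate solutions are corrected with fresh randomness, as in the golfing scheme of Gross \cite{Gro}, and with Grothendieck's inequality, as in \cite{LLV}. Gaussian comparison has also been carried over to a non-Gaussian semidefinite program in work on ellipsoid fitting \cite{BaM,MW,KS}.

Section \ref{sec:dense} develops the framework and proves \eqref{main} for densities bounded away from $0$ and $1$. Section \ref{sec:sparse} covers the remaining densities. Section \ref{sec:planted} treats planted cliques, and Section \ref{sec:disc} lists what is left open.

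\section{Performance analysis framework -- constant density}\label{sec:dense}

We view $\Omega$ as a graph, so that $\Omega\sim G(n,\alpha)$, and we set
\[
\alpha=1-p,\qquad d=n\alpha(1-\alpha),\qquad t_n=\sqrt{\frac{n\alpha}{1-\alpha}}=\frac{\sqrt d}{1-\alpha},\qquad N=\binom n2 .
\]
The matrix $\bar A$ has zero diagonal and entries $\bar A_{ij}=1_{ij\in\Omega}-\alpha$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\|Z\|_{\infty\to1}$ for the maximum of $x^TZy$ over sign vectors. ``With high probability'' (whp) means with probability tending to one.

\subsection{Upper-bounding $\fo$}

\subsubsection{A smooth version of the program}

Index the coordinates of $\R^N$ by pairs of vertices, with standard basis $(\mathbf e_k)$ and all-ones vector $\1$. Let $M(x)$ be the symmetric $n\times n$ matrix with zero diagonal and entries $x_{ij}/\sqrt n$. Fix a smooth $\psi:\R\to\R$ such that $\psi''\ge1$ and $\psi''$ is a constant plus a compactly supported function. Put
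\[
\Phi(z)=\frac n2\tr\psi(M(z-\1)),\qquad L_\Omega=\{z:\ z_e=0\text{ for all }e\in\Omega\}.
\]
Thus $z\in L_\Omega$ exactly when $\sqrt n\,M(z-\1)$ equals $-1$ on $\Omega$. Note that $\nabla\Phi(\1)=0$, because $\psi'(0)I$ is diagonal.

The map $\iota=\sqrt{n/2}\,M$ is an isometry from $\R^N$ into $\R^n\otimes\R^n$. The divided difference formula for the second derivative of a trace function shows that the Hessian of $\Phi$ is
\[
H(z)=\iota^*\Big(\int_0^1\psi''(T_u(z-\1))\,du\Big)\iota,\qquad T_u(x)=uM(x)\otimes I+(1-u)I\otimes M(x).
\]
We have $\|T_u(v)\|\le\sqrt{2/n}\,|v|$ and $\|T_u(v)\|_F\le\sqrt2\,|v|$. By Duhamel's formula, the derivative of $T\mapsto e^{i\omega T}$ in a symmetric direction $U$ is at most $|\omega|$ times the norm of $U$, in either norm. The second derivative has Frobenius norm at most $\omega^2\|U\|\|U\|_F$. Fourier inversion of the compactly supported part of $\psi''$ therefore gives
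\begin{equation}\label{hess}
I\preceq H\preceq CI,\qquad \|H'[v]\|\le\frac{C|v|}{\sqrt n},\qquad \|H'[v]\|_F\le C|v|,\qquad \|H''[v,v]\|_F\le\frac{C|v|^2}{\sqrt n}
\end{equation}
at every point, where primes denote directional derivatives.

\subsubsection{The cost of one constraint}

Fix $\alpha'<1$ and $K<\infty$. In this subsection and the next, $\Omega\sim G(n,a)$ with $a\in[0,\alpha']$, and $s,\tau\in[0,K]$. Constants and $o(1)$ terms are uniform in $(a,s,\tau)$, but may depend on $\psi,\alpha',K$. With $h\sim N(0,I_N)$ independent of $\Omega$, let
\[
\Psi(z)=\Phi(z)+\frac s2|z|^2-\sqrt\tau\langle h,z\rangle,\qquad V=\min_{L_\Omega}\Psi .
\]
From now on $z$ denotes the minimizer. Let $Q$ be the inverse of the compression of $H(z)+sI$ to $L_\Omega$, extended by zero. Then $\|Q\|\le1$, and $Q_{kk}\ge1/(\sup\psi''+s)$ for $k\notin\Omega$. The Jacobian of $h\mapsto z$ is $\sqrt\tau Q$. Strong convexity gives $|z|\le|\nabla\Psi(0)|$, so $\E|z|^2\le CN$.

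For a pair $k$, superscripts $0$ and $1$ indicate that $k$ has been removed from or added to $\Omega$. Write $D_kg=g^1-g^0$ and
\[
r_k=z^0_k,\qquad \chi_k=Q^0_{kk},\qquad w=Q^0\mathbf e_k/\chi_k .
\]
The variables $r_k,\chi_k$ are independent of the event $k\in\Omega$, and
\begin{equation}\label{cav}
z_k=r_k1_{k\notin\Omega},\qquad Q_{kk}=\chi_k1_{k\notin\Omega}.
\end{equation}
Permutations of the vertices preserve the model and act transitively on pairs. Hence $\E r_k^2\le C$.

Since $w_k=1$, the point $z^0-r_kw$ lies in $L_{\Omega\cup k}$. Also $|w|\le C$, the gradient $\nabla\Psi(z^0)$ is orthogonal to $L_{\Omega\setminus k}$, and the projection of $(H(z^0)+sI)w$ onto $L_{\Omega\setminus k}$ is $\mathbf e_k/\chi_k$. Taylor's formula and \eqref{hess} give
\begin{equation}\label{cost}
D_kV\le\Psi(z^0-r_kw)-\Psi(z^0)\le\frac{r_k^2}{2\chi_k}+Cr_k^2\min\Big\{1,\frac{|r_k|}{\sqrt n}\Big\}.
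\end{equation}
They also show that the projection of $\nabla\Psi(z^0-r_kw)$ onto $L_{\Omega\cup k}$ has norm at most $Cr_k^2/\sqrt n$. By strong convexity, these two estimates imply
\begin{equation}\label{dz}
|D_kz|\le C|r_k|,\qquad |D_kz+r_kw|\le Cr_k^2/\sqrt n .
\end{equation}

We next expand $D_kQ$. The inverse of the compression of $H(z^0)+sI$ to $L_{\Omega\cup k}$ is $\tilde Q=Q^0-\chi_kww^T$. With $\Delta=H(z^1)-H(z^0)$ we have $Q^1-\tilde Q=-\tilde Q\Delta Q^1$. By \eqref{hess} and \eqref{dz},
\[
\|\Delta\|_F\le C|r_k|,\qquad\|\Delta\|\le\frac{C|r_k|}{\sqrt n},\qquad\|\Delta+r_kH'(z^0)[w]\|_F\le\frac{Cr_k^2}{\sqrt n}.
\]
In $-\tilde Q\Delta Q^1$ replace $Q^1$ by $\tilde Q$, and then $\Delta$ by $-r_kH'(z^0)[w]$. Each step costs at most $Cr_k^2/\sqrt n$ in Frobenius norm. Replacing $\tilde Q$ by $Q^0$ then costs at most $C|r_k|/\sqrt n$, since $\|\tilde Q-Q^0\|_F\le C$. Moreover, the first and last expressions both have Frobenius norm at most $C|r_k|$. Therefore
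\begin{equation}\label{dQ}
D_kQ=-\chi_kww^T+r_kQ^0H'(z^0)[w]Q^0+\mathcal E_k,\qquad \|\mathcal E_k\|_F\le C|r_k|\min\Big\{1,\frac{1+|r_k|}{\sqrt n}\Big\}.
\end{equation}
In particular $\|D_kQ\|_F\le C(1+|r_k|)$.

\subsubsection{Integrability of $r_e$ and concentration of $\chi_e$}

To average \eqref{cost} we use the logarithmic Sobolev inequality for a product of Bernoulli and Gaussian variables \cite[Chapter 5]{BLM}. For every Bernoulli parameter it gives
\begin{equation}\label{lsi}
\Ent(g^2):=\E\Big[g^2\log\frac{g^2}{\E g^2}\Big]\le\frac12\sum_k\E(D_kg)^2+2\E|\nabla_hg|^2 .
\end{equation}
Apply it to $g=z_e$ and sum over $e$. By \eqref{dz} the right sides add up to at most $C\sum_k\E r_k^2+2\tau N\le CN$. Symmetry gives $\Ent(z_e^2)\le C$, and then \eqref{cav} gives
\begin{equation}\label{ui}
\E\big[r_e^2\log(2+|r_e|)\big]\le C .
\end{equation}
So $r_e^2$ is uniformly integrable. In particular, the error term in \eqref{cost} and $\|\mathcal E_k\|_F^2$ both have expectation $o(1)$.

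Fix $e$. We claim that
\begin{equation}\label{infl}
\sum_{k\ne e}\E(D_k\chi_e)^2\le C,\qquad \sum_{k\ne e}(\E|D_k\chi_e|)^2=o(1).
\end{equation}
By \eqref{cav} it suffices to prove this for $Q_{ee}$ in place of $\chi_e$. By symmetry the first sum is then at most $N^{-1}\sum_k\E\|D_kQ\|_F^2\le C$.

For the second sum we treat the three terms of \eqref{dQ} separately. None of them depends on whether $k\in\Omega$. At the price of a factor $1/(1-\alpha')$, we may thus restrict each expectation to the event $k\notin\Omega$, on which $z^0=z$ and $Q^0=Q$.
\begin{enumerate}
\item The first term contributes at most $C\sum_{k\ne e}(\E Q_{ek}^2)^2$. We have $\sum_kQ_{ek}^2\le1$. The stabilizer of $e$ has orbits of sizes $2(n-2)$ and $\binom{n-2}2$ on the other pairs, so $\E Q_{ek}^2\le C/n$. The contribution is at most $C/n$.
\item Define $\beta\in\R^N$ by $\langle\beta,v\rangle=(QH'(z)[v]Q)_{ee}$. By \eqref{hess}, $|\beta|\le C/\sqrt n$. By Cauchy--Schwarz the second term contributes at most
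\[
C\sum_k(\E|z_k(Q\beta)_k|)^2\le C\,\E|Q\beta|^2\le C/n .
\]
\item By symmetry the third term contributes at most $N^{-1}\sum_k\E\|\mathcal E_k\|_F^2=o(1)$.
\end{enumerate}
This proves \eqref{infl}.

Since $\nabla_hQ_{ee}=-\sqrt\tau Q\beta$, the Gaussian Poincar\'e inequality gives $\Var(\chi_e\mid\Omega)\le C/n$. The function $g=\E[\chi_e\mid\Omega]$ inherits \eqref{infl}, and we bound $\sigma^2=\Var g$ as in \cite{FS}. Let $m_k$ be the martingale differences of $g$ when the pairs are revealed in order. Then
\[
\E|m_k|\le\E|D_kg|,\qquad \sum_k\E(D_jm_k)^2=\E(D_jg)^2,\qquad \Ent(m_k^2)\ge\E m_k^2\,\log\frac{\E m_k^2}{(\E|m_k|)^2}.
\]
The middle identity holds by orthogonality, and the last inequality by Jensen's inequality. The log-sum inequality and \eqref{lsi} now give, when $\sigma>0$,
\[
\sigma^2\log\frac{\sigma^2}{\sum_k(\E|D_kg|)^2}\le\sum_k\Ent(m_k^2)\le\frac12\sum_j\E(D_jg)^2\le C .
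\]
The denominator is $o(1)$, so $\sigma=o(1)$. Hence $\Var\chi_e=o(1)$. As $1/C\le\chi_e\le1$, we conclude from \eqref{cost} and \eqref{ui} that
\begin{equation}\label{meancost}
\E D_eV\le\frac{\E r_e^2}{2\,\E\chi_e}+o(1).
\end{equation}

\subsubsection{Comparison with the auxiliary problem}

Regard $v=\E V/N$, $q=\E|z|^2/N$ and $\chi=\E\tr Q/N$ as functions of $(a,s,\tau)$. The envelope theorem and Gaussian integration by parts give the first two relations below. Differentiating the Bernoulli weights and using \eqref{cav} and \eqref{meancost} gives the third:
\begin{equation}\label{hj}
\partial_sv=\frac q2,\qquad\partial_\tau v=-\frac\chi2,\qquad\partial_av=\E D_eV\le\frac q{2\chi}+o(1).
\end{equation}
For each $n$ these derivatives are continuous up to the boundary of the parameter range. We can now exchange the constraints for the Gaussian field. The hypothesis of the next lemma is the constraint of \eqref{aux} in averaged form, with $m=\alpha'N$.

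\begin{lemma}\label{lem:comp}
Fix $\psi$ as above and $\alpha'\in(0,1)$, and let $\Omega'\sim G(n,\alpha')$. Let $\bar z=\bar z(h)\in\R^N$ satisfy $\E|\bar z|^2=O(N)$ and $\E\langle h,\bar z\rangle\ge(\alpha'N\,\E|\bar z|^2)^{1/2}$. Then
\[
\E\min_{L_{\Omega'}}\Phi\le\E\Phi(\bar z)+o(N).
\]
\end{lemma}
\begin{proof}
Put $\rho=(\E|\bar z|^2/N)^{1/2}$. For $0\le u\le\alpha'$ solve
\[
\dot s=\frac1{\chi(\alpha'-u,s,\tau)},\qquad\dot\tau=\rho^2\dot s^2,\qquad s(0)=\tau(0)=0 .
\]
The right sides are continuous, and $0<\dot s\le(\sup\psi''+s)/(1-\alpha')$. By the theorems of Peano and Gronwall, a solution exists on the whole interval and stays in a square $[0,K]^2$ independent of $n$. By \eqref{hj},
\[
\frac d{du}v(\alpha'-u,s,\tau)\ge-\frac q{2\chi}+\frac q2\dot s-\frac\chi2\dot\tau-o(1)=-\frac{\rho^2}2\dot s-o(1).
\]
Let $s_1,\tau_1$ be the final values. At $u=\alpha'$ no constraints are left, so $\bar z$ is feasible. Hence
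\[
v(\alpha',0,0)\le v(0,s_1,\tau_1)+\frac{\rho^2s_1}2+o(1)\le\frac{\E\Phi(\bar z)}N+\rho^2s_1-\rho\sqrt{\alpha'\tau_1}+o(1).
\]
Cauchy--Schwarz gives $\alpha'\tau_1=\alpha'\rho^2\int_0^{\alpha'}\dot s^2\,du\ge\rho^2s_1^2$, which finishes the proof.
\end{proof}

\subsubsection{From approximate to exact feasibility}

Lemma \ref{lem:comp} controls eigenvalues only on average, while \eqref{dual} asks for exact positivity. In this subsection $\Omega\sim G(n,\alpha)$, and we assume only that $d\to\infty$. We write $\Omega[S]$ for an induced subgraph and use three facts.

First, for disjoint $S_1,S_2$,
\begin{equation}\label{subadd}
\fo(\Omega[S_1\cup S_2])\le\fo(\Omega[S_1])+\fo(\Omega[S_2]).
\end{equation}
Indeed, $P=Y+J$ turns the constraints of \eqref{dual} into $P\succeq J$, $P_{ii}\le t$, and $P=0$ on $\Omega$. Given solutions $(P_1,t_1)$ and $(P_2,t_2)$, the matrix $(t_1+t_2)(P_1/t_1\oplus P_2/t_2)$ dominates $J$ by Cauchy--Schwarz.

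Second, the choice $Y=(\lambda_{\max}(\bar A_S)I-\bar A_S)/(1-\alpha)$ gives
\begin{equation}\label{spec}
\fo(\Omega[S])\le1+\lambda_{\max}(\bar A_S)/(1-\alpha).
\end{equation}

Third, if $Z$ is symmetric with zero diagonal, there is a diagonal matrix $D\succeq0$ with
\begin{equation}\label{groth}
D\succeq Z,\qquad\tr D\le2\|Z\|_{\infty\to1}.
\end{equation}
By semidefinite duality the least such trace is $\max\{\langle Z,X\rangle:X\succeq0,\ X_{ii}=1\}$, so this is Grothendieck's inequality.

\begin{lemma}\label{lem:small}
There is an absolute constant $C$ such that whp, for all $\delta\in(0,1]$ and all $S$ with $|S|\le\delta n$,
\[
\fo(\Omega[S])\le C\Big(\sqrt{\delta\log(e/\delta)}+\frac{\log^2d}{\sqrt d}\Big)t_n .
\]
\end{lemma}
\begin{proof}
Put $\ell_j=\log(en/j)$. There are at most $(4en/j)^j$ choices of a $j$-set and two sign vectors on it. By Bernstein's inequality, whp every set $S$ of every size $j$ satisfies
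\[
\|\bar A_S\|_{\infty\to1}\le Cj\big(\sqrt{dj\ell_j/n}+\ell_j\big).
\]
By \eqref{groth} and \eqref{spec}, at least half of the vertices of $S$ induce a graph with $\fo\le C(\sqrt{dj\ell_j/n}+\ell_j)/(1-\alpha)$. Remove them, and repeat until at most $n/d^2$ vertices remain. There are $O(\log d)$ steps, each with $\ell_j=O(\log d)$. By \eqref{subadd} their total cost is within the stated bound.

If $\alpha\ge\frac12$, the remaining set has $\fo\le n/d^2\le2/(1-\alpha)$. If $\alpha<\frac12$, then $n\alpha\le2d$. The expected number of sets of some size $j\le n/d^2$ that span at least $3j$ pairs of $\Omega$ is then at most
\[
\sum_j\Big[\frac{en}j\Big(\frac{e\alpha j}6\Big)^3\Big]^j\le\sum_{j\ge1}(3/d)^j=o(1).
\]
So whp the remaining set is $6$-colorable, and $\fo\le6$ on it by \eqref{subadd}.
\end{proof}

\begin{lemma}\label{lem:repair}
Fix $\eta>0$. Let $\alpha'=\alpha'(n)\le1$ satisfy $\alpha\le(1-\eta)\alpha'$, and let $t=t(n)\ge0$. Suppose that for each $\epsilon>0$ and all large $n$, one can assign to $\Omega'\sim G(n,\alpha')$ a matrix $Y\succeq0$ such that
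\begin{equation}\label{defect}
\E\Big[\sum_{ij\in\Omega'}(Y_{ij}+1)^2+\sum_i(Y_{ii}-t)^2\Big]\le\epsilon^2nt_n^2 .
\end{equation}
Then $\fo(\Omega)\le t+o(t_n)$ whp.
\end{lemma}
\begin{proof}
Generate $\Omega$ by keeping each pair of $\Omega'$ independently with probability $\pi=\alpha/\alpha'$. Let $Z$ be symmetric and supported on $\Omega'$, with
\[
Z_{ij}=-(Y_{ij}+1)\frac{1_{ij\in\Omega}-\pi}{1-\pi}.
\]
Then $Y+Z=-1$ on $\Omega$. Given $\Omega'$, the upper triangular part $U$ of $Z$ has independent centered entries, with variances at most $(Y_{ij}+1)^2/\eta$. Write $\|U\|_{\infty\to1}=\max_y\sum_i|\sum_jU_{ij}y_j|$. Symmetrization over the rows and the contraction principle give, conditionally on $\Omega'$,
\[
\E\|U\|_{\infty\to1}\le\sum_i\Big(\sum_j\E U_{ij}^2\Big)^{1/2}+2\sum_j\Big(\sum_i\E U_{ij}^2\Big)^{1/2}.
\]
By Cauchy--Schwarz and \eqref{defect}, $\E\|Z\|_{\infty\to1}\le C_\eta\epsilon nt_n$. By \eqref{groth} there is a diagonal $D\succeq0$ with $D+Z\succeq0$ and $\E\tr D\le C_\eta\epsilon nt_n$.

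Let $S$ consist of the vertices with $D_{ii}>\sqrt\epsilon\,t_n$ or $Y_{ii}>t+\sqrt\epsilon\,t_n$. For $\epsilon<1$ we have $\E|S|\le C_\eta\sqrt\epsilon\,n$, so $|S|\le\epsilon^{1/4}n$ with probability at least $1-C_\eta\epsilon^{1/4}$. Outside $S$, the matrix $Y+Z+D$ shows that $\fo\le1+t+2\sqrt\epsilon\,t_n$. Apply Lemma \ref{lem:small} to $S$, use \eqref{subadd}, and let $\epsilon\to0$ after $n\to\infty$.
\end{proof}

\subsubsection{A feasible point of the auxiliary problem}

Now assume $\alpha\to\alpha_\infty\in(0,1)$. Let $\varphi\ge0$ be a bounded Lipschitz function with
\begin{equation}\label{cond}
\E[\xi\varphi(\xi)]>\sqrt{\alpha_\infty(1+\Var\varphi(\xi))}.
\end{equation}
Fix $\alpha'\in(\alpha_\infty,1)$ such that \eqref{cond} also holds with $\alpha'$. Put $\mu=\E\varphi(\xi)$ and $W=M(h)$. Define $\bar z=\1+\bar x$, where $M(\bar x)$ is the off-diagonal part of $\varphi(W)$.

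The map $W\mapsto\varphi(W)$ is Lipschitz in Frobenius norm, so each $\varphi(W)_{ii}$ has variance $O(1/n)$. Its mean tends to $\mu$ by symmetry and the semicircle law. Thus
\begin{equation}\label{diagok}
\E\|M(\bar x)-(\varphi(W)-\mu I)\|_F^2=o(n).
\end{equation}
Since $\|M(\bar x)\|$ is bounded, $\langle\1,\bar x\rangle=O(n^{3/2})=o(N)$. The semicircle law therefore gives
\[
\E|\bar z|^2/N\to1+\Var\varphi(\xi),\qquad \E\langle h,\bar z\rangle/N\to\E[\xi\varphi(\xi)].
\]
So $\bar z$ satisfies the hypothesis of Lemma \ref{lem:comp} for large $n$.

Let $\mathcal I=[-\mu,\sup\varphi-\mu]$ and fix $\delta>0$. Take a smooth $g$ that vanishes on $\mathcal I$, with $0\le g''\le1$, and with $g''=1$ at distance at least $\delta$ from $\mathcal I$. Then
\[
2g(y)\le\operatorname{dist}(y,\mathcal I)^2\le4g(y)+2\delta^2 .
\]
Choose $\psi(y)=y^2/2+g(y)/\delta^2$. By \eqref{diagok} and the Hoffman--Wielandt inequality, $\E\Phi(\bar z)/N\to\frac12\Var\varphi(\xi)$.

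Let $z$ minimize $\Phi$ on $L_{\Omega'}$. For large $n$, Lemma \ref{lem:comp} gives $\E\tr g(M(z-\1))\le C\delta^2n$, where $C$ depends only on $\varphi$. The matrix
\[
\tilde Y=\sqrt n\,\big(M(z-\1)+\mu I\big)
\]
equals $-1$ on $\Omega'$ and $\mu\sqrt n$ on the diagonal. Its positive part $Y$ satisfies $\E\|Y-\tilde Y\|_F^2\le C\delta^2n^2$. As $\delta$ is arbitrary, Lemma \ref{lem:repair} applies with $t=\mu\sqrt n$. We record the outcome.

\begin{lemma}\label{lem:upper}
If $\alpha\to\alpha_\infty\in(0,1)$ and the bounded Lipschitz function $\varphi\ge0$ satisfies \eqref{cond}, then $\fo(\Omega)\le(\E\varphi(\xi)+o(1))\sqrt n$ whp.
\end{lemma}

\subsection{Lower-bounding $\fo$}

For the lower bound we apply the same comparison on the other side of the duality. Let $(Y,t)$ be optimal in \eqref{dual} for the complementary set $\Omega^c$, which is the edge set of $G$. Then $P=Y+J$ vanishes on the edges of $G$, dominates $J$, and has trace at most $nt$. So $P/\tr P$ is feasible in \eqref{primal}, with value at least $n/t$. This is Lov\'asz's inequality \cite{Lov}:
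\begin{equation}\label{product}
\fo(\Omega)\ge n/\fo(\Omega^c).
\end{equation}
Since $\Omega^c\sim G(n,1-\alpha)$, Lemma \ref{lem:upper} bounds the denominator.

\subsection{Matching upper and lower bounds}

The function $c(b)=\E[\xi(\xi-b)_+]$ has derivative $-\E[\xi1_{\xi>b}]<0$ on $(-2,2)$, and $c(-2)=1$, $c(2)=0$. So \eqref{defb} defines $b$ uniquely, and $b$ is continuous in $p$. Since $\mu_-=\mu_++b$,
\[
\Var\,(\xi-b)_+=c(b)-b\mu_+-\mu_+^2=c(b)-\mu_+\mu_- .
\]
Take $b$ with $c(b)=\alpha_\infty$, and let $\varphi(y)=\gamma(\min\{y,2\}-b)_+$ with $\gamma>0$. Then
\[
(\E[\xi\varphi(\xi)])^2-\alpha_\infty(1+\Var\varphi(\xi))=\alpha_\infty(\gamma^2\mu_+\mu_--1).
\]
Thus \eqref{cond} holds whenever $\gamma>(\mu_+\mu_-)^{-1/2}$. As $\E\varphi(\xi)=\gamma\mu_+$, Lemma \ref{lem:upper} yields
\begin{equation}\label{upper}
\fo(\Omega)\le(1+o(1))\,\vartheta_n(p)\qquad\text{whp}.
\end{equation}
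The symmetry of $\xi$ gives $c(-b)=1-c(b)$, and replacing $b$ by $-b$ exchanges $\mu_+$ and $\mu_-$. Hence
\begin{equation}\label{selfdual}
\vartheta_n(p)\,\vartheta_n(1-p)=n .
\end{equation}

\subsection{Connecting all pieces}

\begin{theorem}\label{thm:dense}
Let $p=p(n)$ converge to a limit in $(0,1)$, and let $G\sim G(n,p)$. With $\vartheta_n(p)$ defined by \eqref{defb} and \eqref{main}, we have $\vartheta(G)/\vartheta_n(p)\to1$ in probability.
\end{theorem}
\begin{proof}
The upper bound is \eqref{upper}. For the lower bound, apply \eqref{upper} to $\Omega^c$ and use \eqref{product} and \eqref{selfdual}.
\end{proof}

\subsubsection{Computing the constant}

Put $\kappa(p)=\vartheta_n(p)/t_n=\sqrt{p\mu_+/((1-p)\mu_-)}$. With $b=2\cos\omega$ and $0<\omega<\pi$, direct integration gives
\[
1-p=\frac1\pi\Big(\omega-\frac23\sin2\omega+\frac1{12}\sin4\omega\Big),\qquad
\mu_+=\frac2\pi\Big(\sin\omega-\frac13\sin^3\omega-\omega\cos\omega\Big),
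\]
and $\mu_-=\mu_++2\cos\omega$. As $p\to1$ we have $b\to2$, $c(b)/\mu_+\to2$ and $\mu_-\to2$, so $\kappa(p)\to\frac12$. By \eqref{selfdual}, $\kappa(p)\kappa(1-p)=1$. Thus $\kappa$ extends continuously to $[0,1]$, with the following rounded values.
\begin{center}
\begin{tabular}{|c|ccccccc|}\hline
$b$&$-2$&$-1$&$-0.5$&$0$&$0.5$&$1$&$2$\\\hline
$p$&$0$&$0.127$&$0.294$&$0.5$&$0.706$&$0.873$&$1$\\
$\kappa(p)$&$2$&$1.397$&$1.180$&$1$&$0.848$&$0.716$&$0.5$\\\hline
\end{tabular}
\end{center}

\section{Performance analysis framework -- extreme densities}\label{sec:sparse}

We now let $\alpha$ tend to $0$ or $1$, with $d\to\infty$. Lemmas \ref{lem:small} and \ref{lem:repair} and inequality \eqref{product} remain valid, so only the feasible points have to be supplied.

\subsection{Upper-bounding $\fo$ when $\alpha\to0$}

Fix small $\eta,\nu>0$. Put $\alpha'=\alpha/(1-\eta)$ and $\zeta=2+i\nu$, and let $\bar A',d',t_n'$ refer to $\Omega'\sim G(n,\alpha')$. The matrix $B=-\bar A'/\sqrt{d'}$ equals $-1/t_n'$ on $\Omega'$, and all its entries are at most $1/t_n'=o(1)$ in modulus. Set
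\[
R=(B-\zeta I)^{-1},\qquad m=\E(\xi-\zeta)^{-1}.
\]
Constants below may depend on $\nu$.

The semicircle law holds for $B$, because its off-diagonal entries have variance $1/n$ and are uniformly $o(1)$. Schur's formula gives $R_{11}=(-\zeta-x^TR^{(1)}x)^{-1}$, where $R^{(1)}$ is the resolvent of the minor and $x$ is the rest of the first column. Given the minor, the quadratic form has mean $\tr R^{(1)}/n$ and variance $O(1/d')$. Since $m=(-\zeta-m)^{-1}$, it follows that $\E|R_{ii}-m|^2=o(1)$.

For $e=ij$, let $R^e$ be the resolvent after $B_{ij}$ and $B_{ji}$ are set to zero. It is independent of $B_{ij}$, and $\|R-R^e\|\le C|B_{ij}|$. Consequently
\[
\E|R^e_{ii}-m|^2=o(1),\qquad\sum_{e=ij}\E|R^e_{ij}|^2\le C\,\E(\|R\|_F^2+\|B\|_F^2)\le Cn .
\]
The resolvent expansion gives
\[
R_{ij}=R^e_{ij}-B_{ij}\big(R^e_{ii}R^e_{jj}+(R^e_{ij})^2\big)+O(B_{ij}^2).
\]
By independence,
\[
\E\sum_{ij\in\Omega'}\Big|R_{ij}-\frac{m^2}{t_n'}\Big|^2\le C\alpha'n+o\Big(\frac{\alpha'n^2}{t_n'^2}\Big)=o(n).
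\]
Now $\operatorname{Im}R\succeq0$, $\operatorname{Im}m>0$, and $m\to-1$ as $\nu\to0$. So \eqref{defect} holds for
\[
Y=\frac{t_n'\operatorname{Im}R}{2|\operatorname{Re}m|\operatorname{Im}m},\qquad t=\frac{t_n'}{2|\operatorname{Re}m|}.
\]
Applying Lemma \ref{lem:repair} and then letting $\eta,\nu\to0$, we obtain
\begin{equation}\label{half}
\fo(\Omega)\le(\tfrac12+o(1))\,t_n\qquad\text{whp}.
\end{equation}

\subsection{Upper-bounding $\fo$ when $\alpha\to1$}

Here the spectral bound \eqref{spec} suffices once vertices of atypical degree are removed. As in \cite{BT}, we use nonbacktracking walks. Let $B=\bar A/\sqrt d$, and let $\mathcal B$ be the matrix indexed by ordered pairs with $\mathcal B_{(i,j),(k,l)}=B_{kl}1_{j=k}1_{i\ne l}$. We need two results of Benaych-Georges, Bordenave and Knowles \cite{BBK}.
\begin{enumerate}
\item Suppose the upper triangular entries of a symmetric matrix $B$ are independent and centered, with $\E B_{ij}^2\le1/n$ and $|B_{ij}|\le1/q$, where $1\le q\le n^{1/10}$. Then the spectral radius of $\mathcal B$ is at least $1+\epsilon$ with probability at most $Cn^{3-cq\log(1+\epsilon)}$, for absolute constants $C,c>0$.
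\item For $\lambda>\max|B_{ij}|$, the matrix
\[
\Gamma(\lambda)=\diag\Big(1+\sum_k\frac{B_{ik}^2}{\lambda^2-B_{ik}^2}\Big)-\Big(\frac{\lambda B_{ij}}{\lambda^2-B_{ij}^2}\Big)_{i,j}
\]
is singular if and only if $\lambda$ is an eigenvalue of $\mathcal B$.
\end{enumerate}
Fix $\epsilon>0$ and take $q=\min\{\sqrt d,n^{1/10}\}$. Whp $\Gamma(\lambda)$ is nonsingular for all $\lambda\ge1+\epsilon$. It tends to $I$ as $\lambda\to\infty$, so $\Gamma(1+\epsilon)\succ0$.

Put $\lambda=1+\epsilon$ and $\sigma_i=\sum_kB_{ik}^2$. For large $n$ we have $\lambda^2-B_{ij}^2\ge\lambda$. The off-diagonal entries of $-\lambda\Gamma(\lambda)$ then differ from $B_{ij}$ by at most $B_{ij}^2/\sqrt d$. Diagonal dominance gives
\[
B\preceq\diag\big(\lambda+(1+d^{-1/2})\sigma_i\big).
\]
Each $\sigma_i$ has mean at most $1$ and variance at most $1/d$. So whp only $o(n)$ vertices have $\sigma_i>1+\epsilon$. Use Lemma \ref{lem:small} on these vertices and \eqref{spec} on the others. By \eqref{subadd}, after letting $\epsilon\to0$,
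\begin{equation}\label{two}
\fo(\Omega)\le(2+o(1))\,t_n\qquad\text{whp}.
\end{equation}

\subsection{Connecting all pieces}

\begin{theorem}\label{thm:all}
Let $p=p(n)$ satisfy $np(1-p)\to\infty$, and let $G\sim G(n,p)$. Then
\[
\frac{\vartheta(G)}{\kappa(p)\sqrt{n(1-p)/p}}\longrightarrow1\qquad\text{in probability}.
\]
\end{theorem}
\begin{proof}
By passing to subsequences we may assume that $p$ converges in $[0,1]$. Theorem \ref{thm:dense} covers interior limits. At the endpoints, \eqref{half} and \eqref{two} are the required upper bounds. Inserted into \eqref{product}, each gives the lower bound that matches the other.
\end{proof}

\section{Relating the program to the planted clique problem}\label{sec:planted}

Fix $p\in(0,1)$ and a set $K$ of $k$ vertices. Let $G_K$ be obtained from $G\sim G(n,p)$ by deleting all edges inside $K$. Equivalently, a clique is planted in $\Omega$. For $p=\frac12$, Feige and Krauthgamer \cite{FK} showed that $\vartheta(G_K)=k$ whp once $k\ge C\sqrt n$, for a sufficiently large constant $C$. We keep the part of their certificate that joins $K$ to the other vertices, and use an optimal solution of \eqref{dual} on the rest.

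Assume $k\ge(1+\epsilon)\vartheta_n(p)$. For $i\notin K$ let $d_i$ be the number of $j\in K$ with $ij\notin\Omega$. Whp $d_i\ge pk/2$ for all such $i$. Define
\[
U_{ij}=-1+\frac k{d_i}1_{ij\notin\Omega}\quad(i\notin K,\ j\in K),\qquad R=UU^T/k .
\]
The entries of $U$ are bounded and its rows sum to zero. Given the $d_i$, the rows are independent and uniformly permuted. Hoeffding's inequality for sampling without replacement shows that whp $|R_{il}|\le C\sqrt{\log n/k}$ for all $i\ne l$. Also $R_{ii}\le C$.

For $i,l\notin K$ put $Z_{il}=-R_{il}\bar A_{il}/p$, so that $R+Z$ vanishes on $\Omega$. Given $U$, the entries of $Z$ above the diagonal are independent and centered. The standard norm bound for matrices with bounded independent entries gives, whp,
\[
\|Z\|\le C\sqrt{n\log n/k}=o(\sqrt n).
\]
Let $Y_0$ be optimal in \eqref{dual} for $\Omega[K^c]$. By Theorem \ref{thm:dense}, its diagonal entries are at most $\fo(\Omega)=(1+o(1))\vartheta_n(p)$. Choose a diagonal $D$ so that $Y_0+R+Z+D$ has diagonal $k-1$. Whp $D\succeq\frac\epsilon2\vartheta_n(p)I$, and hence $Y_0+Z+D\succ0$. Set
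\[
Y=\begin{pmatrix}kI-J&U^T\\U&Y_0+R+Z+D\end{pmatrix}.
\]
Let $\Pi$ be the projection of $\R^K$ onto the vectors with zero sum. Since $U=U\Pi$, the quadratic form of $Y$ at $(x,y)$ is
\[
k\,|\Pi x+U^Ty/k|^2+y^T(Y_0+Z+D)y .
\]
So $Y\succeq0$, and its kernel is spanned by $\1_K$. Moreover, $Y$ agrees with $kI-J$ on the diagonal and on all non-edges of $G_K$. Every $X$ feasible in \eqref{primal} for $G_K$ thus satisfies
\begin{equation}\label{slack}
k-\langle J,X\rangle=\langle Y,X\rangle\ge0,
\end{equation}
with equality exactly when $X=\1_K\1_K^T/k$.

\begin{theorem}
Fix $p\in(0,1)$ and $\epsilon>0$. For every $k=k(n)$, whp
\[
\vartheta(G_K)=(1+o(1))\max\{k,\vartheta_n(p)\}.
\]
If $k\ge(1+\epsilon)\vartheta_n(p)$, then whp $\1_K\1_K^T/k$ is the unique optimizer of \eqref{primal} for $G_K$. If $k\le(1-\epsilon)\vartheta_n(p)$, then whp it is not an optimizer.
\end{theorem}
\begin{proof}
For $k\ge(1+\epsilon)\vartheta_n(p)$ use \eqref{slack}. For smaller $k$, enlarge $K$ to a set $K'$ of size $\lceil(1+\epsilon)\vartheta_n(p)\rceil$. Whp $\vartheta(G)\le\vartheta(G_K)\le\vartheta(G_{K'})=|K'|$. Since $\epsilon$ is arbitrary, Theorem \ref{thm:dense} gives the remaining claims.
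\end{proof}

For the classical planted clique problem, the threshold is therefore $k=\sqrt n$ to first order. The certificate stays valid if an adversary adds to $G_K$ any edges that do not lie inside $K$. So the same threshold holds in the semirandom model of \cite{FK}.

\section{Discussion}\label{sec:disc}

Theorem \ref{thm:all} gives the first-order asymptotics of $\vartheta(G(n,p))$ whenever the graph and its complement both have diverging average degree. The case $p=\frac12$ is the theorem of \cite{PX}, of which we obtain a different proof. The two constants of Juh\'asz are the endpoint values of $\kappa$, so neither can be improved uniformly in $p$.

Our argument gives no useful rate of convergence, and the second-order term remains open. It also does not cover the variants of Schrijver and Szegedy, in which some entrywise constraints are inequalities. There the cost of one constraint depends on the whole law of $r_e$, and its second moment no longer suffices.

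\end{document}
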